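\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Odd-hole-free graphs are almost polynomially $\chi$-bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An odd hole is an induced cycle of odd length at least five. Let $G$ be a
graph with no odd hole, with $n$ vertices and clique number $\omega$.
Ho\`ang and McDiarmid conjectured that $\chi(G)\le 2^{\omega-1}$, and it is
not known whether $\chi(G)$ is bounded by a polynomial in $\omega$. We prove
that a polynomial bound holds up to an arbitrarily small power of $n$: for
every $\eps\in(0,1/2]$,
\[
\chi(G)\le n^{\eps}\,\omega^{O(\log(1/\eps))}.
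\]
In particular, $\chi(G)\le\omega^{O(\log\log n)}$. Another consequence is
that $G$ has a stable set of size $n^{1-\eps}$ or a clique of size
$n^{\eta}$, where $\eta>0$ depends only on $\eps$. We also prove the
fractional version of the Ho\`ang--McDiarmid conjecture: the fractional
chromatic number of $G$ is at most $2^{\omega-1}$.
\end{abstract}

\section{Introduction}\label{sec:introduction}
An {\em odd hole} is an induced cycle of odd length at least five, and a
graph is {\em odd-hole-free} if it has none. We write $\chi$, $\omega$,
$\alpha$ and $n$ for the chromatic number, clique number, stability number
and number of vertices of a graph. By the Strong Perfect Graph Theorem
(\cite{SPGT}), $\chi=\omega$ whenever a graph and its complement are both
odd-hole-free. Gy\'arf\'as (\cite{Gya}) conjectured that $\chi$ is still
bounded by a function of $\omega$ when the condition on the complement is
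dropped. Scott and Seymour (\cite{ScoSey}) proved this, with the bound
$2^{2^{\omega+2}}$. They also gave odd-hole-free graphs with
$\chi\ge\omega^{1.14}$.

A graph is {\em $2$-divisible} if each of its induced subgraphs with an edge
can be split into two parts of smaller clique number. Ho\`ang and McDiarmid
(\cite{HoaMcd}) conjectured that odd-hole-free graphs are $2$-divisible, and
so satisfy $\chi\le2^{\omega-1}$. This is true for $\omega\le3$ (Chudnovsky,
Robertson, Seymour and Thomas \cite{K4}). Ho\`ang (\cite{Hoa}) proved it for
(banner, odd hole)-free graphs. For these graphs he also proved
$\chi\le\omega^2$, and he remarked that he knew of no odd-hole-free graphs
whose chromatic number is quadratic in $\omega$.

This leads to the question whether odd-hole-free graphs are {\em polynomially
$\chi$-bounded}, that is, whether their chromatic number is bounded by a
polynomial in $\omega$. Not every $\chi$-bounded class has this property
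(Bria\'nski, Davies and Walczak \cite{BDW}). Polynomial bounds are known when
certain other graphs are excluded as well, for instance the bull (Chudnovsky
and Sivaraman \cite{ChuSiv}) or the five-vertex path (Nguyen \cite{Ngu}).
See \cite{Survey} for more background.

In this paper we prove a polynomial bound for all odd-hole-free graphs, at
the price of a factor $n^{\eps}$. There is an absolute constant $c$ such that
\begin{equation}\label{eq:main}
\chi(G)\le n^{\eps}\,\omega^{c\log(1/\eps)}
\end{equation}
for every odd-hole-free graph $G$ and every $\eps\in(0,1/2]$
(Theorem~\ref{thm:coloring}). Since $\eps$ may depend on $G$, this gives
$\chi\le\omega^{O(\log\log n)}$. So the chromatic number is quasi-polynomial
in $\omega$ as long as $n\le 2^{\omega^{O(1)}}$, and a counterexample to
$\chi\le2^{\omega-1}$ must have at least $2^{2^{\Omega(\omega/\log\omega)}}$
vertices.

The bound (\ref{eq:main}) is also a Ramsey-type statement. Chudnovsky, Scott,
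Seymour and Spirkl (\cite{C5}) proved the Erd\H{o}s--Hajnal conjecture for
the cycle $C_5$. Hence an odd-hole-free graph has a clique or a stable set of
size $n^{\eta}$, for some small constant $\eta>0$. We show that the exponent
for the stable set can be taken arbitrarily close to $1$, while the clique
stays of polynomial size (Corollary~\ref{cor:ramsey}). For comparison, the
bound of \cite{ScoSey} gives a stable set of size $n^{1-\eps}$ only when
$\omega\le\log\log n$. Even the conjectured bound $2^{\omega-1}$ would give
one only when $\omega=O(\log n)$.

We do not prove the Ho\`ang--McDiarmid conjecture, and we are not able to
remove the dependence on $n$ from (\ref{eq:main}). We do prove the fractional
version of the conjecture, with no restriction on $n$: a graph is
odd-hole-free if and only if it is fractionally $2$-divisible
(Theorem~\ref{thm:fractional}). Thus every odd-hole-free graph has a stable
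set of size at least $n/2^{\omega-1}$. None of our proofs uses the Strong
Perfect Graph Theorem.

Section~\ref{sec:background} contains definitions and a few standard tools.
Section~\ref{sec:fractional} treats fractional $2$-divisibility.
Section~\ref{sec:structure} is the main part of the paper; there we analyze a
minimal graph with no large stable set and show that it cannot exist. The
bounds on the chromatic number are deduced in Section~\ref{sec:coloring}, and
Section~\ref{sec:conclusions} lists two open problems.

\section{Definitions and background}\label{sec:background}
\subsection{Definitions}
Graphs are finite and simple, and logarithms are to base $2$. The {\em
length} of a path is its number of edges, and its {\em parity} is the parity
of its length. Let $G$ be a graph and $X\subseteq V(G)$. We write $\alpha(X)$
and $\omega(X)$ for $\alpha(G[X])$ and $\omega(G[X])$. The set of vertices
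outside $X$ with a neighbor in $X$ is $N(X)$, and $N[X]=N(X)\cup X$. A
subscript, as in $N_H(X)$, means that neighborhoods are taken in the induced
subgraph $H$. Two disjoint sets are {\em complete} to each other if all edges
between them are present, and {\em anticomplete} if none is.

A pair $(S,X)$ of disjoint sets of vertices is {\em shielded} if every two
non-adjacent vertices of $S$ are joined by an induced path whose interior is
disjoint from $X$ and anticomplete to $X$. This property passes to subsets of
$S$ and $X$. Two consecutive distance layers from a vertex form a shielded
pair. The following parity argument is also basic in \cite{ScoSey}.

\begin{observation}\label{obs:parity}
Let $(S,X)$ be a shielded pair in an odd-hole-free graph $G$, and let
$s,s'\in S$ be distinct. Consider the induced paths of $G[X]$ of length at
least one in which the first vertex is the only neighbor of $s$ and the last
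vertex is the only neighbor of $s'$. All these paths have the same parity.
\end{observation}
\begin{proof}
Let $Q$ be the edge $ss'$ if it exists, and otherwise a path from $s$ to $s'$
as in the definition. Each of the paths in question forms with $Q$ an induced
cycle of length at least four. This cycle must be even.
\end{proof}

\subsection{The Hall ratio}
The {\em Hall ratio} $\rho(X)$ is the maximum of $|Y|/\alpha(Y)$ over all
non-empty $Y\subseteq X$. We put $\rho(\emptyset)=0$ and
$\rho(G)=\rho(V(G))$. The next observation is immediate from the definition.

\begin{observation}\label{obs:hall}
\begin{description}
\item[(i)] $\rho$ is monotone, and $\rho(X\cup Y)\le\rho(X)+\rho(Y)$.
\item[(ii)] If $X$ is anticomplete to $Y$, then
$\rho(X\cup Y)=\max(\rho(X),\rho(Y))$.
\item[(iii)] If every $Y_0\subseteq X$ has a subset $Y$ with $|Y|\ge p|Y_0|$
and $\rho(Y)\le m$, then $\rho(X)\le m/p$. \qed
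\end{description}
\end{observation}

A {\em blow-up} of $G$ is a non-empty graph obtained by substituting a
possibly empty stable set for each vertex of $G$. By linear programming
duality, the fractional chromatic number $\chi_f(G)$ is the maximum of
$|V(G')|/\alpha(G')$ over all blow-ups $G'$ of $G$. No two vertices of an odd
hole have the same neighbors, so blow-ups of odd-hole-free graphs are
odd-hole-free.

\subsection{Three tools}
Seinsche (\cite{Sei}) proved that a graph with at least two vertices and no
induced four-vertex path $P_4$ is disconnected or has a disconnected
complement. Landau (\cite{Lan}) observed that every tournament has a vertex
from which all other vertices can be reached by directed paths of length at
most two. The third tool is the isolation argument of Valiant and Vazirani
(\cite{ValVaz}), in the following form.

\begin{lemma}\label{lem:isolation}
Let $j\ge0$ be an integer and let $|S|\le2^j$. There is a random subset $S'$
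of $S$ with the following property. Whenever
$\emptyset\ne A\subseteq B\subseteq S$ and $|B|\le2|A|$, with probability at
least $1/(16(j+1))$ the set $S'\cap B$ has exactly one element, and this
element is in $A$.
\end{lemma}
\begin{proof}
Choose $i\in\{1,\ldots,j+1\}$ uniformly, and put each element in $S'$
independently with probability $q=2^{-i}$. If $i=\lceil\log|B|\rceil+1$, then
$1/4<q|B|\le1/2$, and the event has probability
$|A|q(1-q)^{|B|-1}\ge1/16$.
\end{proof}

\section{The fractional 2-divisibility of odd-hole-free graphs}
\label{sec:fractional}
Call a set $X\subseteq V(G)$ {\em nested} if there is a set
$A\subseteq V(G)-X$ such that every vertex of $X$ has a neighbor in $A$ and,
for every edge $xy$ of $G[X]$, one of $N(x)\cap A$ and $N(y)\cap A$ contains
the other. Every clique of a nested set has a common neighbor in $A$, so
$\omega(X)<\omega(G)$.

The proof of the next lemma is a breadth-first search in which only a stable
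subset of each layer is allowed to have children. It can also be viewed as a
repeated contraction of even pairs, an operation that goes back to Fonlupt
and Uhry (\cite{FonUhr}).

\begin{lemma}\label{lem:nested}
Let $G$ be odd-hole-free and let $m\ge1$. If $\rho(X)\le m$ for every nested
set $X$, then $\rho(G)\le2m$.
\end{lemma}
\begin{proof}
The hypothesis passes to induced subgraphs. So it is enough to prove
$\alpha(G)\ge|V(G)|/(2m)$, which we do by induction on $|V(G)|$.

Choose a vertex $v$ and put $X_0=A_0=\{v\}$. For $i\ge0$, let
\[
X_{i+1}=N(A_i)-(X_0\cup\cdots\cup X_i),
\]
and let $A_{i+1}$ be a largest stable subset of $X_{i+1}$. Stop when
$X_{i+1}$ is empty, and let $U$ be the union of the sets $X_i$. Each $A_i$ is
anticomplete to $V(G)-U$, and to $X_j$ for all $j\ge i+2$. Hence the sets
$A_i$ together induce a bipartite graph $B$, whose sides are given by the
parity of $i$.

We claim that $X_{i+1}$ is nested, with $A=A_i$. Otherwise there are adjacent
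$x,y\in X_{i+1}$ and $a,b\in A_i$ such that $a\,x\,y\,b$ is an induced path.
Then $i\ge1$. The set $A_0\cup\cdots\cup A_{i-1}$ is connected and contains
neighbors of $a$ and of $b$, so it contains the interior of an induced path
$P$ from $a$ to $b$. The path $P$ lies in $B$, so it is even, and its
interior is anticomplete to $\{x,y\}$. Thus $P$ forms an odd hole with $x$
and $y$. This proves the claim.

It follows that $|A_i|\ge|X_i|/m$ for all $i$. So one side of $B$ has at
least $|U|/(2m)$ vertices. Add to it the stable set of $G-U$ given by the
induction hypothesis.
\end{proof}

Say that $G$ is {\em fractionally $2$-divisible} if every induced subgraph
$H$ of $G$ with an edge has an induced subgraph $H'$ with
$\omega(H')<\omega(H)$ and $\chi_f(H')\ge\chi_f(H)/2$. Since $\chi_f$ is
subadditive, $2$-divisible graphs have this property.

\begin{theorem}\label{thm:fractional}
A graph is fractionally $2$-divisible if and only if it is odd-hole-free.
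Consequently, every odd-hole-free graph $G$ satisfies
$\chi_f(G)\le2^{\omega(G)-1}$.
\end{theorem}
\begin{proof}
An odd hole has $\omega=2$ and $\chi_f>2$, so it is not fractionally
$2$-divisible. Conversely, let $H$ be an odd-hole-free graph with an edge.
Let $m$ be the largest value of $\chi_f(H')$ over the induced subgraphs $H'$
of $H$ with $\omega(H')<\omega(H)$. Let $X$ be a nested set in a blow-up of
$H$. Then $\omega(X)<\omega(H)$, so every non-empty subset of $X$ induces a
blow-up of one of these graphs $H'$. Hence $\rho(X)\le m$. By
Lemma~\ref{lem:nested}, every blow-up of $H$ has Hall ratio at most $2m$, and
so $\chi_f(H)\le2m$. The last assertion follows by induction on $\omega(G)$.
\end{proof}

\section{The structure of critical graphs}\label{sec:structure}
Let $0<\eps\le1/2$ and let $d\ge2$ be an integer. An odd-hole-free graph $G$
is {\em $(\eps,d)$-critical} if
\[
|V(G)|^{1-\eps}>\alpha(G)\,\omega(G)^d
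\]
and no proper induced subgraph of $G$ satisfies this inequality. Our aim is
to show that there is no such graph when $d$ is a large multiple of
$\log(1/\eps)$.

Here is the plan. A critical graph is an expander, and every set whose clique
number is at most half that of the graph has a comparatively tiny Hall ratio.
We use the absence of odd holes to show that several other kinds of sets have
a tiny Hall ratio too. Such sets have few vertices, and we put them together
to obtain a cutset that violates the expansion.

Some ingredients are borrowed. Expansion in a minimal counterexample is used
in a similar way by Nguyen, Scott and Seymour (\cite{NSS}).
Lemmas~\ref{lem:comb} and~\ref{lem:dense} adapt the ``comb'' argument of
\cite{C5}. Bounding a set by finding a large set complete to it is the method
of \cite{SSS} and \cite{Ngu}. In the last step we grow a connected set one
vertex at a time, as in the path argument of Gy\'arf\'as (\cite{Gya}), and we
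use the ball-growing technique of Awerbuch (\cite{Awe}).

\subsection{First properties}
Throughout this section $G$ is $(\eps,d)$-critical. We write $V=V(G)$,
$n=|V|$ and $\omega=\omega(G)$; note that $\omega\ge2$. Put
\[
K=\frac{n}{\alpha(G)},\qquad r(X)=\frac{\rho(X)}{K},\qquad
\delta=2^{-d},\qquad L=\lceil d/\eps\rceil .
\]
Observation~\ref{obs:hall} holds for $r$ as well.

\begin{lemma}\label{lem:basic}
Let $X\subseteq V$.
\begin{description}
\item[(i)] $|X|/n\le r(X)\le(|X|/n)^{\eps}\,(\omega(X)/\omega)^d$.
\item[(ii)] If $\omega(X)\le\omega/2$ or $|X|\le2^{-L}n$, then
$r(X)\le\delta$. In particular, if $X$ is complete to $Y$, then
$r(X)\le\delta$ or $r(Y)\le\delta$.
\item[(iii)] If $|X|\le2n/3$, then $|N(X)|\ge\eps|X|/3$.
\end{description}
\end{lemma}
\begin{proof}
The first inequality in (i) holds because $\alpha(X)\le\alpha(G)$. For a
non-empty proper subset $Y$ of $V$ we have
$|Y|/\alpha(Y)\le|Y|^{\eps}\omega(Y)^d$, while $K>n^{\eps}\omega^d$. Hence
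\[
|Y|/\alpha(Y)\le K(|Y|/n)^{\eps}(\omega(Y)/\omega)^d .
\]
This also holds for $Y=V$. It gives (i), and (ii) follows.

The same inequality gives $\alpha(Y)\ge\alpha(G)(|Y|/n)^{1-\eps}$. Apply this
to the anticomplete sets $X$ and $Y=V-N[X]$. If $|X|\le2n/3$, we obtain
\[
1\ge\Big(\frac{|X|}{n}\Big)^{1-\eps}+\Big(\frac{|Y|}{n}\Big)^{1-\eps}
\ge\Big(\frac32\Big)^{\eps}\frac{|X|}{n}+\frac{|Y|}{n}.
\]
Since $(3/2)^{\eps}\ge1+\eps/3$, this proves (iii).
\end{proof}

To avoid carrying constants, we write $a\preceq b$ to mean that
\[
a\le\eps^{-C}\min(1,b)^{1/C}\quad\text{for an absolute constant } C\ge1 .
\]
The constant $C$ never depends on $\eps$, $d$, $G$, or the sets and numbers
under discussion. Increasing $C$ weakens the inequality. The relation
$\preceq$ is transitive, and since $\eps\le1/2$, it is preserved when a
bounded number of left-hand sides are added. Moreover,
\begin{equation}\label{eq:absorb}
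\text{if } a\preceq\delta,\text{ then } La\preceq\delta ,
\end{equation}
because $L\le2d/\eps$ and $d\le2C\,2^{d/(2C)}=2C\delta^{-1/(2C)}$. Several
lemmas below conclude that $r(X)\preceq\mu$ for a given $\mu>0$. As $r\le1$,
we may assume $\mu\le1$ in their proofs.

\begin{lemma}\label{lem:cograph}
Let $Y\subseteq V$ be partitioned into classes, each with $r\le\mu$. Suppose
that any two classes are complete or anticomplete, and that no four vertices
from distinct classes induce a $P_4$. Then $r(Y)\le\mu^{1/2}$.
\end{lemma}
\begin{proof}
We show that $r(Y)\le\mu^{1/2}\omega(Y)/\omega$, by induction on the number
of classes. For one class, $r(Y)\le\mu^{1/2}r(Y)^{1/2}$, and we use
Lemma~\ref{lem:basic}(i) and $d\ge2$. Otherwise, by Seinsche's theorem, $Y$
splits into two unions of classes that are anticomplete or complete to each
other. In the first case we use Observation~\ref{obs:hall}(ii). In the second
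case the clique numbers add, and we use Observation~\ref{obs:hall}(i).
\end{proof}

\subsection{Covers}
Let $(X_s:s\in S)$ be a family of subsets of $V$. A set $Y$ is {\em split} by
$S'\subseteq S$ if each vertex of $Y$ lies in $X_s$ for exactly one
$s\in S'$. The non-empty sets $Y\cap X_s$ with $s\in S'$ are then the {\em
classes} of $Y$. The next lemma reduces arbitrary covers to split sets.

\begin{lemma}\label{lem:cover}
Let $X$ be the union of a family $(X_s:s\in S)$ with $r(X_s)\le\mu$ for all
$s$. Suppose that every split set $Y$ satisfies $r(Y)\preceq\nu$, where $\nu$
is the largest value of $r$ on a class of $Y$. Then $r(X)\preceq\mu$.
\end{lemma}
\begin{proof}
Let $C$ be the constant in the hypothesis. Cover $X$ greedily, taking at each
step a set $X_s$ with the most uncovered vertices. Step $i$ covers at most
$n/i$ new vertices. For $j\ge0$, let $U_j$ be the set of vertices first
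covered at a step $i$ with $2^j\le i<2^{j+1}$. By the greedy choice at step
$2^j$, we have $|X_s\cap U_j|\le2^{-j}n$ for every $s$. So
Lemma~\ref{lem:basic}(i) gives
\[
r(X_s\cap U_j)\le\min(\mu,2^{-\eps j})\le\mu^{1/2}\,2^{-\eps j/2}.
\]
The set $U_j$ is covered by at most $2^j$ members of the family. Apply
Lemma~\ref{lem:isolation} to these members, taking for $A=B$ those that
contain a given vertex. It shows that every $Y_0\subseteq U_j$ has a split
subset of size at least $|Y_0|/(16(j+1))$. By Observation~\ref{obs:hall},
\[
r(X)\le\sum_{j\ge0}r(U_j)
\le16\,\eps^{-C}\mu^{1/(2C)}\sum_{j\ge0}(j+1)\,2^{-\eps j/(2C)} .
\]
The last sum equals $(1-2^{-\eps/(2C)})^{-2}$, which is at most
$(4C/\eps)^2$.
\end{proof}

\begin{lemma}\label{lem:local}
If $r(N[v]\cap X)\le\mu$ for every $v\in X$, then $r(X)\preceq\mu$.
\end{lemma}
\begin{proof}
We may assume $X\ne\emptyset$, so that $\mu\ge1/K$. Let $Z$ be a nested set
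of $G[X]$, with $A\subseteq X$ as in the definition. Cover $Z$ by the sets
$N(a)\cap Z$ for $a\in A$. Since $Z$ is nested, the classes of a split set
are pairwise anticomplete. So Lemma~\ref{lem:cover} gives $r(Z)\preceq\mu$.
Now apply Lemma~\ref{lem:nested} to $G[X]$.
\end{proof}

Suppose $X$ is partitioned into classes. A {\em link} between distinct
classes $U$ and $U'$ is an induced path of $G[X]$ of length at most three,
with one end in $U$, the other in $U'$, and no interior vertex in $U\cup U'$.
The partition is a {\em parity partition} if, for any two classes, all links
between them have the same parity.

\begin{lemma}\label{lem:partition}
If $X$ has a parity partition in which every class has $r\le\mu$, then
$r(X)\preceq\mu$.
\end{lemma}
\begin{proof}
Let $v\in X$, and let $Y$ be the set of neighbors of $v$ in $X$ that are not
in the class of $v$. Suppose $y,y'\in Y$ are non-adjacent and lie in distinct
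classes. Then $y\,v\,y'$ is a link, so there is no link of length one or
three between these two classes. It follows that the partition, restricted to
$Y$, satisfies the hypothesis of Lemma~\ref{lem:cograph}. Hence
$r(N[v]\cap X)\le\mu+\mu^{1/2}$, and Lemma~\ref{lem:local} applies.
\end{proof}

\begin{lemma}\label{lem:shield}
Let $(S,X)$ be a shielded pair such that every vertex of $X$ has a neighbor
in $S$. If $r(N(s)\cap X)\le\mu$ for every $s\in S$, then $r(X)\preceq\mu$.
\end{lemma}
\begin{proof}
Cover $X$ by the sets $N(s)\cap X$. By Observation~\ref{obs:parity}, the
classes of a split set form a parity partition of it. The result follows from
Lemmas~\ref{lem:partition} and~\ref{lem:cover}.
\end{proof}

\subsection{Large neighborhoods}
Let $u$ be a vertex, let $T\subseteq N(u)$, and let $x,y$ be adjacent
vertices outside $N[u]$. Since $G$ has no induced $C_5$,
\begin{equation}\label{eq:c5}
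(T\cap N(x))-N(y)\ \text{ is complete to }\ (T\cap N(y))-N(x).
\end{equation}
By Lemma~\ref{lem:basic}(ii), one of these two sets has $r\le\delta$.

\begin{lemma}\label{lem:comb}
Let $T\subseteq N(u)$ and let $Q$ be a clique disjoint from $N[u]$. If
$r(T-N(y))\le\mu$ for every $y\in Q$, then the set of vertices of $T$ with a
non-neighbor in $Q$ has $r\preceq\mu$.
\end{lemma}
\begin{proof}
Cover this set by the sets $T-N(y)$ for $y\in Q$. By (\ref{eq:c5}), the
classes of a split set are pairwise complete. Apply Lemmas~\ref{lem:cograph}
and~\ref{lem:cover}.
\end{proof}

\begin{lemma}\label{lem:dense}
Suppose $d$ is larger than a suitable absolute constant. If $W\subseteq V$
and $r(W-N(v))\le\mu$ for every $v\in W$, then $r(W)\preceq\mu$.
\end{lemma}
\begin{proof}
Put $W_1=W$. While $W_i\ne\emptyset$, choose $u_i\in W_i$ so that
$\mu_i=r(W_i-N(u_i))$ is as large as possible. Let $Q_i$ be a largest clique
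of $W_i-N(u_i)$, and let $W_{i+1}$ be the set of vertices of $W_i$ adjacent
to $u_i$ and to all of $Q_i$. The union of the sets $Q_i$ is a clique, so
$\sum|Q_i|\le\omega$. By Lemma~\ref{lem:basic}(i),
$\mu_i^{1/d}\le|Q_i|/\omega$.

Either $Q_i=\{u_i\}$ or $Q_i$ is disjoint from $N[u_i]$. In the second case
we apply Lemma~\ref{lem:comb} with $T=W_i\cap N(u_i)$. In both cases we get
$r(W_i-W_{i+1})\le\eps^{-C}\mu_i^{1/C}$, with $C$ absolute. If $d\ge2C$, this
is at most $\eps^{-C}\mu^{1/(2C)}|Q_i|/\omega$. Now sum over $i$.
\end{proof}

\begin{lemma}\label{lem:king}
There is a positive number $\theta\preceq\delta$ such that, for every vertex
$u$, the set $X=\{x\notin N[u]: r(N(x)\cap N(u))>\theta\}$ has
$r(X)\le\delta$.
\end{lemma}
\begin{proof}
Let $\theta'\preceq\delta$ be the bound given by Lemma~\ref{lem:comb} for
$\mu=2\delta$, and put $\theta=\theta'+\delta$. Let $Q$ be a non-empty clique
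in $X$, and write $T_x=N(x)\cap N(u)$. By (\ref{eq:c5}), the edges of $Q$ can
be oriented so that $r(T_x-T_y)\le\delta$ whenever $x\to y$. By Landau's
observation, some $x\in Q$ has $r(T_x-T_y)\le2\delta$ for all $y\in Q$.

Apply Lemma~\ref{lem:comb} with $T=T_x$. It shows that the set of vertices of
$T_x$ adjacent to all of $Q$ has $r>\theta-\theta'=\delta$. So this set
contains a clique of size more than $\omega/2$, and $|Q|<\omega/2$. Hence
$r(X)\le\delta$.
\end{proof}

The next lemma replaces the single vertex $u$ of Lemma~\ref{lem:king} by a
whole layer $R$. It is the key step of the proof.

\begin{lemma}\label{lem:heavy}
There is a positive number $\sigma\preceq\delta$ with the following property.
Let $R,S,X$ be disjoint sets such that $(R,S\cup X)$ is shielded, $R$ is
anticomplete to $X$, and every vertex of $S$ has a neighbor in $R$. If
$r(N(x)\cap S)>\sigma$ for every $x\in X$, then $r(X)\preceq\delta$.
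\end{lemma}
\begin{proof}
Put $p=1/(16(L+1))$, and $\theta_j=\theta+2j\delta$ for $0\le j\le L+1$,
where $\theta$ is as in Lemma~\ref{lem:king}. Let $\sigma_1$ and $\sigma_2$
be the bounds given by Lemma~\ref{lem:shield} for $\mu=\delta$ and for
$\mu=\theta_{L+1}$. Put $\sigma=\sigma_1+2\sigma_2/p$. By (\ref{eq:absorb}),
$\sigma\preceq\delta$.

Let $X_0\subseteq X$. We will find a subset $X_2$ of $X_0$ of size at least
$p^2|X_0|/(2(L+1))$ that has a parity partition whose classes have
$r\le\delta$. This suffices, by Lemma~\ref{lem:partition},
Observation~\ref{obs:hall}(iii) and (\ref{eq:absorb}).

\medskip\noindent{\em Step 1: reducing the size of $R$.}
As long as possible, choose a vertex of $R$ that has more than $2^{-L}n$
neighbors in $S$ not adjacent to any vertex chosen earlier. Let $R^+$ be the
set of chosen vertices, and let $S^+=S\cap N(R^+)$. Then $|R^+|\le2^L$. By
Lemma~\ref{lem:basic}(ii), the neighborhood in $S-S^+$ of each vertex of $R$
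has $r\le\delta$. So $r(S-S^+)\le\sigma_1$, and therefore
\begin{equation}\label{eq:splus}
r(N(x)\cap S^+)>2\sigma_2/p\quad\text{for every }x\in X .
\end{equation}

\medskip\noindent{\em Step 2: making neighbors in $R$ unique.}
Let $R'\subseteq R^+$ be the random set of Lemma~\ref{lem:isolation}. Let
$S'$ be the set of vertices of $S^+$ with exactly one neighbor in $R'$. Each
vertex of $S^+$ is in $S'$ with probability at least $p$. For $x\in X_0$, fix
a set $Y_x\subseteq N(x)\cap S^+$ that attains the Hall ratio of
$N(x)\cap S^+$. The random variable $|Y_x\cap S'|/|Y_x|$ is at most $1$ and
has mean at least $p$. So it is at least $p/2$ with probability at least
$p/2$, and in that case $r(N(x)\cap S')>\sigma_2$ by (\ref{eq:splus}).

Hence we can fix $R'$ and a set $X_1\subseteq X_0$ with $|X_1|\ge p|X_0|/2$
such that $r(N(x)\cap S')>\sigma_2$ for all $x\in X_1$. For $u\in R'$, put
$T_u=N(u)\cap S'$. These sets are pairwise disjoint.

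\medskip\noindent{\em Step 3: assigning a vertex of $R'$ to $x$.}
For $x\in X_1$ and $0\le j\le L+1$, put
\[
R_j(x)=\{u\in R': r(T_u\cap N(x))>\theta_j\}.
\]
These sets decrease with $j$ and have at most $2^L$ elements. The last one is
non-empty, for otherwise Lemma~\ref{lem:shield} applied to
$(R',N(x)\cap S')$ would give $r(N(x)\cap S')\le\sigma_2$. So
$|R_j(x)|\le2|R_{j+1}(x)|$ for some $j\le L$. Fix a value of $j$ that works
for at least $|X_1|/(L+1)$ vertices $x$.

Apply Lemma~\ref{lem:isolation} to $R'$, with $A=R_{j+1}(x)$ and $B=R_j(x)$.
We obtain $R''\subseteq R'$ and $X_2\subseteq X_1$, with
$|X_2|\ge p|X_1|/(L+1)$, such that every $x\in X_2$ has a vertex
$u(x)\in R''$ with
\begin{equation}\label{eq:gap}
\begin{aligned}
r(T_{u(x)}\cap N(x))&>\theta_j+2\delta,\\
r(T_u\cap N(x))&\le\theta_j\qquad\text{for all }u\in R''-\{u(x)\}.
\end{aligned}
\end{equation}
Partition $X_2$ according to the value of $u(x)$. By Lemma~\ref{lem:king},
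every class has $r\le\delta$.

\medskip\noindent{\em Step 4: this is a parity partition.}
Let $x_1\ldots x_k$ be a link, so that $2\le k\le4$. Put $u=u(x_1)$ and
$u'=u(x_k)$. Let $P$ be the set of vertices of $T_u$ whose only neighbor on
the link is $x_1$. We claim that $r(P)>\delta$.

For $i\ge2$ we have $u(x_i)\ne u$, and so $r(T_u\cap N(x_i))\le\theta_j$. If
$k=2$, the claim follows from (\ref{eq:gap}). If $k\ge3$, then (\ref{eq:c5})
applied to the edge $x_2x_3$ gives
\[
r\big(T_u\cap(N(x_2)\cup N(x_3))\big)\le\theta_j+\delta .
\]
So the set of vertices of $T_u$ adjacent to $x_1$ and to neither $x_2$ nor
$x_3$ has $r>\delta$. When $k=4$, none of these vertices is adjacent to
$x_4$, since it would form a $C_5$ with the link. This proves the claim.

In the same way, the set $P'$ of vertices of $T_{u'}$ whose only neighbor on
the link is $x_k$ has $r(P')>\delta$. The sets $P$ and $P'$ are disjoint, and
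by Lemma~\ref{lem:basic}(ii) they are not complete to each other. Choose
non-adjacent $s\in P$ and $s'\in P'$. Then $s\,x_1\ldots x_k\,s'$ is an
induced path of $G[S\cup X]$. On this path $s$ is the only neighbor of $u$,
and $s'$ is the only neighbor of $u'$. By Observation~\ref{obs:parity}, the
parity of $k$ is determined by $u$ and $u'$.
\end{proof}

\subsection{Small cutsets}
A set $I$ of vertices of a graph $H$ is {\em initial} if, for some vertex $v$
and some $i\ge0$, it consists of all vertices at distance less than $i$ from
$v$ in $H$, together with a non-empty set of vertices at distance $i$.

\begin{lemma}\label{lem:ball}
There is a positive number $\kappa\preceq\delta$ with the following property.
Let $I$ be an initial set of an induced subgraph $H$ of $G$. Put $S=N_H(I)$
and $D=V(H)-N_H[I]$. Then there is a set $Z\subseteq D$ with
$r(Z)\le\kappa$ such that the following hold.
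\begin{description}
\item[(i)] Every vertex of $D-Z$ has at most $\kappa n$ neighbors in $S$.
\item[(ii)] Let $t\ge1$ be an integer, let $D'\subseteq D-Z$, and let
$x\in D'$ have at least $2^{-L}n$ neighbors in $D'$. Then there is a set $B$
with $N[x]\cap D'\subseteq B\subseteq D'$ such that
$|N(B)\cap D'|\le|B|/t$ and $|N(B)\cap S|\le t\kappa n$.
\end{description}
\end{lemma}
\begin{proof}
Let $v$ and $i$ be as in the definition of an initial set, and let $V_h$ be
the set of vertices at distance $h$ from $v$ in $H$, with
$V_{-1}=\emptyset$. Put
\[
R_1=V_{i-1},\quad S_1=S\cap V_i,\qquad R_2=I\cap V_i,\quad S_2=S\cap V_{i+1}.
\]
Then $S=S_1\cup S_2$. For $k=1,2$, the set $R_k$ is anticomplete to $D$, and
every vertex of $S_k$ has a neighbor in $R_k$. Paths through the layers that
precede $R_k$ show that $(R_k,S_k\cup D)$ is shielded. Let $\sigma$ be as in
Lemma~\ref{lem:heavy}, and put
\[
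Z=\{x\in D: r(N(x)\cap S)>2\sigma\}.
\]
Two applications of Lemma~\ref{lem:heavy} give $r(Z)\preceq\delta$. By
Lemma~\ref{lem:basic}(i), statement (i) holds if $\kappa\ge2\sigma$.

For (ii), let $B_j$ be the set of vertices at distance $j$ from $x$ in
$G[D']$. Take the least $h\ge1$ with
$|B_{h+1}|\le|B_0\cup\cdots\cup B_h|/t$, and put
$B=B_0\cup\cdots\cup B_h$. Then $n\ge|B|\ge2^{-L}n(1+1/t)^{h-1}$. So
$h-1\le tL$, and $h+1\le2tL$.

For $0\le j\le h$, let $Y_j$ be the set of vertices of $S$ that have a
neighbor in $B_j$ and none in $B_0\cup\cdots\cup B_{j-1}$. Paths through
$B_0\cup\cdots\cup B_{j-1}$ show that $(B_j,Y_j)$ is shielded. Since $B_j$ is
disjoint from $Z$, Lemma~\ref{lem:shield} with $\mu=2\sigma$ gives
$r(Y_j)\le\kappa'$, for a number $\kappa'\preceq\delta$. Hence
$|N(B)\cap S|\le2tL\kappa'n$. So (ii) holds if $\kappa\ge2L\kappa'$. By
(\ref{eq:absorb}), we can meet all the requirements with
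$\kappa\preceq\delta$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ such that, for every $\eps\in(0,1/2]$,
every odd-hole-free graph $G$ with $n\ge1$ vertices satisfies
\[
\alpha(G)\ge\frac{n^{1-\eps}}{\omega(G)^{c_0\log(1/\eps)}} .
\]
\end{theorem}
\begin{proof}
Put $\tau=\eps/100$, $b=\eps\tau/4$ and $t=\lceil4/b\rceil$. Let $\kappa$ be
as in Lemma~\ref{lem:ball}. We want $d$ to be large enough for
Lemma~\ref{lem:dense}, and we want each of the following numbers to be at
most $b/4$:
\begin{itemize}
\item $\delta$ and $t\kappa$;
\item the bound of Lemma~\ref{lem:dense} for $\mu=\kappa+\delta$;
\item the bound of Lemma~\ref{lem:local} for $\mu=2\delta$.
\end{itemize}
All these numbers are at most $\eps^{-C}2^{-d/C}$ for an absolute constant
$C$, and $b/4=\eps^2/1600$. So there is a suitable integer
$d\le c_0\log(1/\eps)$, with $c_0$ absolute. If the theorem fails, there is
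an $(\eps,d)$-critical graph $G$. We derive a contradiction.

We begin with two consequences of Lemma~\ref{lem:basic}(iii).
\begin{equation}\label{eq:twosides}
\text{If $|N(B)|\le bn$, then $|B|\le\tau n$ or $|V-B|\le\tau n$.}
\end{equation}
Indeed, if $|B|\le2n/3$, then $|B|\le3bn/\eps=3\tau n/4$. Otherwise the same
bound holds for the set $V-N[B]$, whose neighbors lie in $N(B)$. Then
$|V-B|\le3\tau n/4+bn\le\tau n$.
\begin{equation}\label{eq:balanced}
\text{If every component of $G-X$ has at most $n/3$ vertices, then
$|X|\ge\eps n/9$.}
\end{equation}
Indeed, we may assume $|X|\le2n/3$. Then some union of components of $G-X$
has between $n/3$ and $2n/3$ vertices, and its neighbors lie in $X$.

Let $W$ be the set of vertices of degree more than $2\tau n$. Next we show
that
\begin{equation}\label{eq:high}
|W|\le bn/4 .
\end{equation}
Let $v\in W$, and apply Lemma~\ref{lem:ball} with $H=G$ and $I=\{v\}$. Note
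that $|Z|\le\kappa n$. Suppose that some $x\in W$ lies in $D-Z$. Then $x$ has
more than $2\tau n-2\kappa n\ge\tau n\ge2^{-L}n$ neighbors in $D-Z$. Let $B$
be given by Lemma~\ref{lem:ball}(ii), with $D'=D-Z$. Then $|B|>\tau n$, and
\[
|N(B)|\le|Z|+n/t+t\kappa n\le bn .
\]
But $V-B$ contains $N(v)$, contrary to (\ref{eq:twosides}). Hence
$W-N(v)\subseteq Z\cup\{v\}$, and $r(W-N(v))\le\kappa+\delta$. This holds for
every $v\in W$. So Lemma~\ref{lem:dense} gives $r(W)\le b/4$, which proves
(\ref{eq:high}).

Now let $H=G-W$. By (\ref{eq:balanced}) and (\ref{eq:high}), $H$ has a
component with more than $n/3$ vertices. List the vertices of this component
in order of distance from one of them. Let $I$ be the shortest initial
segment of the list with $|N_H[I]|>\tau n$. The last vertex of $I$ has degree
at most $2\tau n$, and $1/n\le\delta\le\tau$ by Lemma~\ref{lem:basic}. So
\begin{equation}\label{eq:initial}
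\tau n<|N_H[I]|\le3\tau n+1\le4\tau n .
\end{equation}

Apply Lemma~\ref{lem:ball} to $H$ and $I$, obtaining $S$, $D$ and $Z$. Start
with $D'=D-Z$ and $F=\emptyset$. As long as some vertex of $D'$ has at least
$2^{-L}n$ neighbors in $D'$, take a set $B$ as in Lemma~\ref{lem:ball}(ii)
and call it a {\em ball}. Add $N(B)\cap D'$ to $F$, and delete $N[B]$ from
$D'$.

The balls are pairwise disjoint and anticomplete, and at the end
$|F|\le n/t\le bn/4$. Also at the end, $r(N[x]\cap D')\le2\delta$ for every
$x\in D'$, by Lemma~\ref{lem:basic}(ii). So $|D'|\le bn/4$ by
Lemma~\ref{lem:local}. For every ball $B$,
\[
|N(B)|\le|W|+|Z|+|F|+|N(B)\cap S|\le bn .
\]
Since $B$ is disjoint from $N_H[I]$, it follows from (\ref{eq:twosides}) and
(\ref{eq:initial}) that $|B|\le\tau n$.

Finally, let $X=W\cup Z\cup F\cup D'\cup N_H[I]$. Every component of $G-X$
lies in a ball, and so has at most $\tau n$ vertices. But
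$|X|\le bn+4\tau n\le\eps n/20$, contrary to (\ref{eq:balanced}).
\end{proof}

\section{Coloring odd-hole-free graphs}\label{sec:coloring}
\begin{theorem}\label{thm:coloring}
There is an absolute constant $c$ such that, for every $\eps\in(0,1/2]$,
every odd-hole-free graph $G$ with $n$ vertices satisfies
\[
\chi(G)\le n^{\eps}\,\omega(G)^{c\log(1/\eps)} .
\]
\end{theorem}
\begin{proof}
We may assume $\omega=\omega(G)\ge2$. Put $M=\omega^{c_0\log(1/\eps)}$. Color
$G$ by repeatedly removing a largest stable set, and number the vertices
$n,n-1,\ldots,1$ in the order of their removal. Just before the color class
of vertex $i$ is removed, at least $i$ vertices are present. By
Theorem~\ref{thm:main}, this class has at least $i^{1-\eps}/M$ vertices. The
number of colors is the sum, over all vertices, of the reciprocal of the size
of their class. Hence
\[
\chi(G)\le M\sum_{i=1}^{n}i^{\eps-1}\le\frac{Mn^{\eps}}{\eps}.
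\]
Since $1/\eps\le\omega^{\log(1/\eps)}$, we may take $c=c_0+1$.
\end{proof}

\begin{corollary}\label{cor:loglog}
Every odd-hole-free graph $G$ with $n\ge4$ vertices and clique number
$\omega\ge2$ satisfies $\chi(G)\le\omega^{(c+1)\log\log n}$. In particular,
if $\chi(G)>2^{\omega-1}$, then
$\log\log n>(\omega-1)/((c+1)\log\omega)$.
\end{corollary}
\begin{proof}
Take $\eps=1/\log n$ in Theorem~\ref{thm:coloring}. Then
$n^{\eps}=2\le\omega^{\log\log n}$.
\end{proof}

\begin{corollary}\label{cor:ramsey}
Let $0<\eps\le1$ and $\eta=\eps/(2c_0\log(2/\eps))$. Every odd-hole-free
graph with $n$ vertices has a stable set of size at least $n^{1-\eps}$ or a
clique of size at least $n^{\eta}$.
\end{corollary}
\begin{proof}
If $\omega<n^{\eta}$, then $\omega^{c_0\log(2/\eps)}<n^{\eps/2}$. Apply
Theorem~\ref{thm:main} with $\eps/2$ in place of $\eps$.
\end{proof}

\section{Conclusions and open problems}\label{sec:conclusions}
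We have proved that odd-hole-free graphs are polynomially $\chi$-bounded up
to a factor $n^{\eps}$, and that the Ho\`ang--McDiarmid conjecture holds
fractionally. The factor $n^{\eps}$ enters the proof only through
Lemma~\ref{lem:basic}. There it makes a critical graph an expander, and it
gives sets with few vertices a small Hall ratio. A bound free of $n$ would
have to deal with graphs that are glued together along many cutsets of small
chromatic number. The following is weaker than polynomial $\chi$-boundedness,
and it may be the natural next step.

\begin{problem}
Is there a constant $d$ such that every odd-hole-free graph has a stable set
of size at least $n/\omega^d$?
\end{problem}

We also do not know whether the base $2$ in Theorem~\ref{thm:fractional} can
be made arbitrarily close to $1$ for large $\omega$.

\begin{problem}
Do odd-hole-free graphs satisfy $\chi_f\le2^{o(\omega)}$?
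\end{problem}

\end{document}
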